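# Infinite groups of finite exponent that are limits of finite groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the Burnside problem for sofic groups in the negative. For every composite $n$ with sufficiently large odd part, there is an infinite two-generator group of exponent $n$ that is locally embeddable into finite groups. Consequently, no finite set of relations $w^n=1$ bounds the order, or the exponent, of a finite two-generator group.

## 1. Introduction

Let $F$ be free on $f_1,\dots,f_m$, where $m\ge2$, and let $B(m,n)=F/F^n$. The Burnside problem has two classical answers, which point in opposite directions.

* The group $B(m,n)$ is infinite for large $n$. This is due to Novikov and Adian [NA] for odd $n$, and to Ivanov [I] and Lysenok [L] in general. Odd $n\ge557$ suffices [ART], and the bound $413$ has been announced [MMS].
* The *finite* $m$-generator groups of exponent $n$ have bounded order. This is the restricted Burnside problem, solved by Zelmanov [Z]. Equivalently, a finitely generated residually finite group of finite exponent is finite.

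Can an infinite finitely generated group of finite exponent be approximated by finite groups at all? A quotient $\Gamma$ of $F$ is *locally embeddable into finite groups* (LEF) if, for every $L$, some finite quotient of $F$ satisfies exactly the same relations of length at most $L$ as $\Gamma$. Residually finite groups are LEF, and LEF groups are sofic.

Weiss asked whether free Burnside groups are sofic ([W]; see [P, Question 9.4]). Ol'shanskii asked whether there is $L=L(m,n)$ such that a finite $m$-generator group has exponent at most $n$ as soon as $w^n=1$ for all products $w$ of at most $L$ generators [K, Problem 12.64]. Non-sofic groups of finite exponent were recently obtained by Ersoy [E], using work of Sandhu and Thom. To my knowledge, no infinite finitely generated group of finite exponent was known to be sofic.

**Theorem A.** *There is a constant $k_0$ with the following property. Let $k\ge k_0$ be odd, let $p\ge2$ be any integer, and put $n=kp$ and $N=F^k$. Then*
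$$\Gamma=F/[N,N]N^p$$
*is an infinite group of exponent $n$ which is LEF, and hence sofic.*

*Moreover, for every $L$ there is a homomorphism $\psi$ from $F$ to a virtually special hyperbolic group such that $\psi(F)$ maps onto $B(m,k)$, and a word of length at most $L$ lies in $\ker\psi$ if and only if it is trivial in $\Gamma$.*

This covers every composite $n$ whose odd part is at least $k_0^2$.

**Corollary B.** *For $n$ as in Theorem A and every $L$, the group*
$$\langle f_1,\dots,f_m\mid w^n=1\text{ for all words with }|w|\le L\rangle$$
*has finite quotients of arbitrarily large exponent. It has an infinite quotient that is linear over $\mathbb Z$, and a finite-index subgroup that maps onto a non-abelian free group.*

Thus Ol'shanskii's question has a negative answer for these exponents, and Zelmanov's theorem does not extend to LEF groups. The case of prime $n$, which Ol'shanskii singles out, is not settled here. Neither is the case of small odd part, nor the soficity of $B(m,n)$ itself.

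A *hole* in a graph is an induced cycle of length at least $4$. Call a finitely generated group $Q$ *square-free* if every finite subset of $Q$ lies in a finite symmetric generating set whose Cayley graph has no hole of length $4$. Section 2 deduces Theorem A from Agol's theorem and the following result.

**Theorem C.** *For odd $k\ge k_0$, the group $B(m,k)$ is the direct limit of a sequence $F=G_0\twoheadrightarrow G_1\twoheadrightarrow\cdots$ of infinite square-free hyperbolic groups.*

Sections 3–6 prove Theorem C without using earlier results on Burnside groups.

**Sources of ideas.** Section 2 uses a partially commutative version of the Magnus embedding. Osajda [O] used homology covers of Cayley graphs to make Burnside groups act on cube complexes. The scheme of coning off short axes and rescaling is due to Delzant and Gromov [DG]; see also Coulon [Co]. Lemma 2 is a version of a result of Haglund and Świątkowski [HŚ]. Lemma 4 is a windmill argument in the style of [DGO], and its use for lifting polygons follows [DHS]. The new ingredients are Proposition 1 and condition (C) of Section 4, which passes to each successive quotient without loss.

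## 2. From square-free groups to finite groups

We use the following known facts.

1. Let $W$ be a graph product of groups. For a finite, possibly empty, clique $\sigma$ of the defining graph, let $W_\sigma$ be the product of its vertex groups. The cosets $xW_\sigma$ are the vertices of a CAT(0) cube complex whose cubes are the intervals for inclusion [D].
2. In a CAT(0) cube complex, a connected set of vertices spans a convex subcomplex if, whenever it contains three vertices of a square, it contains the fourth [Ch].
3. The 1-skeleton of a CAT(0) cube complex is hyperbolic if it does not contain isometrically embedded $j\times j$ grids for arbitrarily large $j$ [CDEHV].
4. A hyperbolic group acting properly and cocompactly on a CAT(0) cube complex is virtually special [A]. It therefore has a finite-index subgroup that embeds in a right-angled Artin group [HW]. In particular it is linear over $\mathbb Z$, residually finite and virtually torsion-free.

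**Proposition 1.** *Let $Q=F/N$ be square-free, and let $p\ge2$ and $L\ge1$. There are a virtually special hyperbolic group $\Lambda$ and a homomorphism $\psi:F\to\Lambda$ with $\ker\psi\le N$, such that a word of length at most $L$ lies in $\ker\psi$ if and only if it lies in $[N,N]N^p$.*

*Proof.* Let $E=Q\times\{1,\dots,m\}$ be the edge set of the standard Cayley graph of $Q$, where $(q,i)$ runs from $q$ to $qf_i$. A word $w$ defines a path starting at $1$. Its *flow* is the function $E\to\mathbb Z/p$ counting signed crossings. This Cayley graph has fundamental group $N$, and a path with zero flow is closed. Hence $w\in[N,N]N^p$ if and only if its flow is zero.

Choose a finite symmetric set containing the ball of radius $L$ in $Q$ whose Cayley graph $T$ has no hole of length $4$. For $\sigma\subset E$, let $V(\sigma)\subset Q$ be the set of endpoints of its edges. Call $e,e'\in E$ *compatible* if $V(\{e,e'\})$ is a clique of $T$. Put
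$$W=\langle s_e\ (e\in E)\mid s_e^p=1,\ [s_e,s_{e'}]=1\text{ for compatible }e,e'\rangle ,$$
and let $\Sigma$ be the cube complex of this graph product. Pairwise compatible sets have bounded size, since cliques of $T$ do.

*Step 1: $\Sigma$ is hyperbolic.* Label the edge $xW_\sigma\subset xW_{\sigma\cup\{e\}}$ by $e$. Opposite sides of a square have equal labels, and adjacent sides have compatible labels. So in a grid, each horizontal label is compatible with each vertical label.

Suppose there were both an incompatible pair of horizontal labels and an incompatible pair of vertical labels. Choosing two distinct non-adjacent endpoints from each pair would give a hole of length $4$ in $T$. Hence the labels in one direction form a pairwise compatible set $\sigma$.

A path starting at $xW_\tau$ with labels in $\sigma$ visits only cosets $xuW_{\tau'}$ with $u\in W_\sigma$ and $\tau'\triangle\tau\subset\sigma$. There are at most $(2p)^{|\sigma|}$ of these. So isometric square grids have bounded size, and Fact 3 applies.

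*Step 2: a convex subcomplex.* Define a homomorphism $\partial$ from $W$ to the additive group of $(\mathbb Z/p)[Q]$ by $\partial s_{(q,i)}=qf_i-q$. Put $z(x)=1+\partial x$. Its coefficients sum to $1$, so its support is nonempty. Define
$$\operatorname{supp}(xW_\sigma)=\operatorname{supp}z(x)\cup V(\sigma).$$
This does not depend on the representative $x$, and it increases with the coset.

Let $\Sigma'$ be the subcomplex spanned by the vertices whose support is a clique of $T$. Consider a square with bottom $xW_\sigma$ and top $xW_{\sigma\cup\{e,e'\}}$, three of whose vertices lie in $\Sigma'$. If the top is among them, all four lie in $\Sigma'$. Otherwise $\operatorname{supp}(xW_{\sigma\cup\{e\}})$, $\operatorname{supp}(xW_{\sigma\cup\{e'\}})$ and $V(\{e,e'\})$ are cliques. Any two points of the support of the top lie together in one of these, so the top lies in $\Sigma'$.

By Fact 2, the component $\Sigma_0$ of $\Sigma'$ containing the vertex $\{1\}$ is convex. It is therefore a hyperbolic CAT(0) cube complex.

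*Step 3: a geometric action.* The group $W\rtimes Q$ acts on $W$ by $(w,q)x=w\,q(x)$, and hence acts on $\Sigma$. Consider its subgroup
$$\Lambda'=\{(w,q):z(w)=q\}.$$
For $(w,q)\in\Lambda'$ we have $z((w,q)x)=qz(x)$, so $\Lambda'$ preserves $\Sigma'$. Conversely, if $z(x')=qz(x)$, then $(x'q(x)^{-1},q)$ belongs to $\Lambda'$ and sends $x$ to $x'$.

Supports are nonempty and $T$ is locally finite, so $\Sigma'$ is locally finite. Up to the action of $Q$, only finitely many elements of the group ring are supported on cliques, so $\Lambda'$ acts cocompactly on $\Sigma'$. If $(w,q)\in\Lambda'$ fixes $x\in W$, then $q$ preserves the finite nonempty set $\operatorname{supp}z(x)$, and $q$ determines $w$. As the cosets $xW_\sigma$ are finite, all vertex stabilizers are finite.

The stabilizer $\Lambda$ of $\Sigma_0$ in $\Lambda'$ thus acts properly and cocompactly on $\Sigma_0$. It is hyperbolic, and it is virtually special by Fact 4.

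*Step 4: the homomorphism.* Put $\psi(f_i)=(s_{(1,i)},f_i)\in\Lambda'$. The vertices $\{1\}$ and $\psi(f_i)\{1\}$ are both adjacent to $W_{\{(1,i)\}}\in\Sigma'$. Hence $\psi(F)\le\Lambda$, and clearly $\ker\psi\le N$.

The $W$-coordinate of $\psi(w)$ is the product of the elements $s_e^{\pm1}$ along the path of $w$. If $|w|\le L$, these edges are pairwise compatible, so the $s_e$ generate a direct product of copies of $\mathbb Z/p$. Thus $\psi(w)=1$ exactly when the flow of $w$ is zero. ∎

**Proof of Theorem A, assuming Theorem C.** A finite group is finitely presented, so if $B(m,k)$ were finite it would equal some $G_s$. Hence $B(m,k)$ is infinite, and so is $\Gamma$. The group $\Gamma$ satisfies $x^{kp}=1$ and maps onto $(\mathbb Z/kp)^m$, so it has exponent $n$.

Given $L$, choose $s$ so that $G_s$ and $B(m,k)$ have the same relations of length at most $L$. A word of length at most $L$ then has zero flow for $G_s$ if and only if it has zero flow for $B(m,k)$. Proposition 1, with $Q=G_s$, gives $\psi$. Since $\psi(F)$ is residually finite, $\Gamma$ is LEF. ∎

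**Proof of Corollary B.** Apply Theorem A with $nL$ in place of $L$. The group in question maps onto $\psi(F)$, which is infinite, linear over $\mathbb Z$ and virtually torsion-free. An element of infinite order has arbitrarily large order in finite quotients of $\psi(F)$.

The group $\psi(F)$ is not virtually abelian, since it maps onto $B(m,k)$. So it has a non-abelian finite-index subgroup that embeds in a right-angled Artin group. Such a subgroup maps onto a non-abelian free group [AM]. ∎

## 3. Convexity, angles and rotations

Graphs are simple, and sets of vertices are identified with induced subgraphs. We write $A^{+j}$ for the $j$-neighbourhood of $A$, and $\operatorname{Lk}(v)$ for the subgraph on the neighbours of $v$. A set is *convex* if it contains all geodesics between its vertices. It is *$q$-quasiconvex* if its $q$-neighbourhood contains them.

A connected graph is *7-systolic* if it has no hole of length at most $6$ and its flag complex is simply connected. We use three known properties of such graphs.

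* **(S1)** Geodesic triangles are $\delta$-slim, for an absolute integer $\delta\ge1$ [JŚ, Theorem 2.1].
* **(S2)** A connected set $A$ is convex provided that, whenever two distinct non-adjacent vertices of $A$ have a common neighbour in $A$, all their common neighbours lie in $A$ [Ch], [JŚ].
* **(S3)** Every finite group of automorphisms preserves a nonempty clique [CO].

Put $\ell=8\delta+8$. A hole is *short* if its length is at most $\ell$. A graph is *good* if it is 7-systolic and has no short hole. Throughout this section we work in a good graph, which need not be locally finite.

**Lemma 2.** *Neighbourhoods of convex sets are convex. The convex hull of a $q$-quasiconvex set $A$ lies in $A^{+(q+3\delta)}$.*

*Proof.* Let $D$ be connected, and suppose any two of its vertices at distance at most $4$ are joined in $D$ by a path of length at most $\ell-4$. We claim that $D^{+1}$ is convex.

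Otherwise, by (S2), two non-adjacent vertices $x,y\in D^{+1}$ have a common neighbour $z\notin D^{+1}$. There is a path from $x$ to $y$ of length at most $\ell-2$ with interior in $D$. A shortest such path forms a short hole together with $z$. This proves the claim, and with it the first assertion.

The union $A_1$ of all geodesics between vertices of $A$ is $2\delta$-quasiconvex and lies in $A^{+q}$. The claim applies to $D=A_1^{+2\delta}$, with paths of length at most $2\delta+(4\delta+4)+2\delta=\ell-4$. ∎

For $x\ne v$, let $\pi_v(x)$ be the set of neighbours of $v$ lying on geodesics from $v$ to $x$. For $x,y\ne v$, define the *angle*
$$\angle_v(x,y)=\operatorname{diam}\bigl(\pi_v(x)\cup\pi_v(y)\bigr)\in[0,\infty],$$
measured in the path metric of $\operatorname{Lk}(v)$. Angles at $v$ satisfy the triangle inequality. The *turn* of a path at an interior vertex is the angle there between the preceding and following vertices. Put $\beta=24\delta+12$.

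**Lemma 3.**

(a) *If $D$ is convex and $v\in D^{+1}\setminus D$, then $\angle_v(x,y)\le3$ for all $x,y\in D^{+1}\setminus\{v\}$.*

(b) *If $x,y$ lie in a convex set that avoids $v$, then $\angle_v(x,y)\le3$. If they are joined by a path of length $j\ge1$ that avoids $v$, then $\angle_v(x,y)\le3j$.*

(c) *If some geodesic from $x$ to $y$ avoids $v$, then $\angle_v(x,y)\le\beta$.*

*Proof.* (a) By convexity, $\pi_v(x)\cup\pi_v(y)\subset D^{+1}$, and $D\cap\operatorname{Lk}(v)$ is a clique. So it suffices to show that each neighbour $u\in D^{+1}\setminus D$ of $v$ has a common neighbour with $v$ in $D$. Choose $b,b'\in D$, adjacent to $v,u$ respectively, with $d(b,b')$ minimal. Then $d(b,b')\le3$. If $b\ne b'$, a geodesic $[b,b']$ together with $u,v$ is a hole of length at most $6$.

(b) If $C$ is convex and $d(v,C)=j\ge1$, apply (a) to $D=C^{+(j-1)}$. The statement on paths follows because edges are convex.

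(c) The convex hull of a geodesic lies in its $4\delta$-neighbourhood. So (b) applies to the part of the geodesic before its first vertex in the ball $\{v\}^{+4\delta}$, and to the part after its last such vertex. The rest has length at most $8\delta+2$. The total angle is at most $6+3(8\delta+2)=\beta$. ∎

**Lemma 4.** *Let a group $G$ act on a good graph. For each vertex $v$ let $N_v\le G$ be a possibly trivial subgroup fixing $v$, with $gN_vg^{-1}=N_{gv}$. Suppose that $\Theta>\beta+3$, and that each nontrivial element of $N_v$ moves every vertex of $\operatorname{Lk}(v)$ by at least $\Theta$ in $\operatorname{Lk}(v)$. Let $N$ be generated by all the $N_v$, and fix a vertex $o$.*

*Then there is a rank function from $N$ to a well-ordered set with the following property. For every $g\in N\setminus N_o$ there are a vertex $v\notin\{o,go\}$ and $\rho\in N_v$ such that*
$$\angle_v(o,go)\ge\Theta-3\qquad\text{and}\qquad\operatorname{rank}(\rho g)<\operatorname{rank}(g).$$

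*Proof.* Suppose $D$ is convex and invariant under $H=\langle N_v:v\in D\rangle$. Put $B=D^{+1}$, $H'=\langle N_v:v\in B\rangle$ and $D'=H'B$. Each $g\in H'$ can be written as
$$g=\rho_1\cdots\rho_jh,\qquad h\in H,\quad\rho_i\in N_{u_i},\quad u_i\in B\setminus D.$$
Take $j$ minimal, so that $\rho_i\ne1$ and $u_i\ne u_{i+1}$. Suppose $j\ge1$. Put $g_0=1$, $g_i=\rho_1\cdots\rho_i$ and $v_i=g_iu_i=g_{i-1}u_i$. Choose any $v_0\in B\setminus\{v_1\}$ and $v_{j+1}\in gB\setminus\{v_j\}$. Lemma 3(a) and the triangle inequality give
$$\angle_{v_i}(v_{i-1},v_{i+1})\ge\Theta-3\qquad(1\le i\le j).$$

If $v_{i-1}$ lies on a geodesic from $v_0$ to $v_i$, then $\pi_{v_i}(v_{i-1})\subset\pi_{v_i}(v_0)$. By Lemma 3(c), every geodesic from $v_0$ to $v_{i+1}$ then passes through $v_i$. By induction, the concatenation of the segments $[v_i,v_{i+1}]$ is a geodesic. Hence
$$\angle_{v_i}(v_0,v_{j+1})\ge\Theta-3\qquad(1\le i\le j).\tag{1}$$
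So every geodesic from $v_0$ to $v_{j+1}$ passes through all the $v_i$, and lies in $\bigcup g_iB\subset D'$.

Given two vertices of $D'$, translate them by $H'$ so that the first lies in $B$ and the second in $\rho_1\cdots\rho_jB$, with $j$ as small as possible. Either $j=0$, or minimality shows that they can serve as $v_0,v_{j+1}$. Thus $D'$ is convex. Also $H'=\langle N_v:v\in D'\rangle$.

Iterate this construction from $D_0=\{o\}$ and $H_0=N_o$. We obtain groups $H_i$ with union $N$. Give the elements of $N_o$ rank $(0,0)$, and give $g\in H_i\setminus H_{i-1}$ rank $(i,j)$, with $j$ minimal as above. Order ranks lexicographically. Since $o\in D_{i-1}$, we may take $v_0=o$ and $v_{j+1}=go$ in (1). Then $v=u_1$ and $\rho=\rho_1^{-1}$ are as required. ∎

## 4. The induction hypothesis

An action on a graph is *geometric* if it has finite vertex stabilizers and finitely many orbits of vertices and edges. Let $G$ act geometrically on a good graph $X$. Then $G$ is hyperbolic.

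For $h\in G$ of infinite order, let $\tau(h)$ be its stable translation length, and let $E(h)$ be the maximal virtually cyclic subgroup containing it. Let $A(h)$ be the convex hull of the union of the geodesic lines joining its two fixed points at infinity. This set depends only on $E(h)$.

By Lemma 2 and standard hyperbolic geometry [CDP], there is an integer $\kappa\ge1$, depending only on $\delta$, with the following properties.

* **(H1)** Suppose $g$ moves both endpoints of a geodesic $\gamma$ by at most $u$. There is an integer $s$ with $|s|\le d(\gamma(0),g\gamma(0))$ such that $d(g\gamma(i),\gamma(i+s))\le\kappa$ whenever $\gamma(i)$ is at least $2u+\kappa$ from both ends.
* **(H2)** The element $h$ moves each vertex of $A(h)$ by at most $\tau(h)+\kappa$. If $\tau(h)\ge\kappa$, then $d(x,A(h))\le d(x,hx)$ for all $x$.

Put $r=6\kappa$. Applying (H1) repeatedly gives:

* **(H3)** Suppose $g,h$ move both endpoints of $\gamma$ by at most $u$. A word of length at most $6$ in $g,h$, with both exponent sums zero, moves by at most $r$ each vertex of $\gamma$ that is at least $8u+\kappa$ from both ends.

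Write
$$\mathcal S(x,y)=\{g\in G:d(x,gx)\le r,\ d(y,gy)\le r\}.$$

**Definition.** Fix positive integers $M,R$ and an odd integer $k$. A *stage* is a group $G$ acting geometrically on a good graph $X$ so that the following hold.

* **(F)** Every finite subgroup of $G$ is cyclic, of order dividing $k$.
* **(A)** If $d(x,y)\ge R$, then $\mathcal S(x,y)$ has at most $M$ elements and contains no nontrivial subgroup.
* **(C)** There is a $G$-invariant symmetric relation $\bowtie$ on the nonempty convex subsets of $X$, whose graph has no short hole, and such that
$$C\cap C'\ne\emptyset\ \Longrightarrow\ C\bowtie C'\ \Longrightarrow\ d(C,C')\le2.$$

Any indexed family of nonempty convex sets, with repetitions allowed, also has no short hole for $\bowtie$. Indeed, two indices of the same set have the same closed neighbourhood, so they cannot both lie in a hole.

**Lemma 5.** *There is an integer $K\ge1$, depending only on $M$, such that the following hold in every stage.*

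(a) *If $h$ has infinite order, then $\tau(h)>1/M$ and $E(h)$ is infinite cyclic.*

(b) *Let $u\ge1$ and $d(x,y)\ge K(R+u)$. Any $g\ne1$ that moves $x$ and $y$ by at most $u$ has infinite order, and $x,y\in A(g)^{+Ku}$. All such elements $g$ have the same $E(g)$.*

(c) *Let $u\ge K(R+r)$ and $d(x,y)\ge20u$. If $g,h$ have infinite order and move $x$ and $y$ by at most $u$, then $E(g)=E(h)$.*

It is important that the factor $20$ in (c) does not depend on $M$.

*Proof.* (a) If $\tau(h)\le1/M$, then $1,h,\dots,h^M$ move every vertex of $A(h)$ by at most $r$. This contradicts (A).

By (S3), a finite normal subgroup of $E(h)$ moves some vertex $o$ by at most $1$. By normality it moves every $h^jo$ by at most $1$, so it is trivial by (A). Thus $E(h)$ is infinite cyclic or infinite dihedral. Since $k$ is odd, (F) excludes the latter.

(b) We take $K$ large in terms of $M$ and $\kappa$. Suppose $g$ has finite order, and choose $o$ moved by at most $1$ by all its powers. We may assume $d(o,x)\ge d(x,y)/2$. The elements $1,g,\dots,g^M$ move $x$ by at most $Mu$. By (H1) applied to $[o,x]$, they all lie in some $\mathcal S(x',y')$ with $d(x',y')\ge R$. Two of them coincide, so this set contains $\langle g\rangle$, contrary to (A).

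So $g$ has infinite order. Applying (H2) to $g^{\kappa M}$ gives $x,y\in A(g)^{+\kappa Mu}$.

Let $h$ be another such element. By (H3) and (A), two of the commutators $g^ihg^{-i}h^{-1}$, $0\le i\le M$, coincide. So $h$ commutes with a nontrivial power of $g$, and $E(h)=E(g)$.

(c) We may assume that $c=ghg^{-1}h^{-1}\ne1$. By (H3), the elements $c$, $gcg^{-1}$ and $hch^{-1}$ move two vertices at distance at least $u$ from each other by at most $r$. By (b), they have infinite order and $E(c)=E(gcg^{-1})=E(hch^{-1})$. Hence $g,h\in E(c)$. ∎

We now fix the constants, in this order:
$$c_0=160\cdot13\beta(2r+3),\qquad M=\max\{(2r+1)^2,\ 2c_0+1\},$$
$$K=K(M),\qquad J=3Kc_0+10,\qquad R=6r+2J.$$
Next fix an integer $t\ge K(R+r)$, large enough in terms of $\delta$ for Section 5.4. Finally, $k$ is odd and sufficiently large compared with all these constants. The notation $O(1)$ means a bound independent of $k$ and of the stage.

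## 5. The inductive step

**Proposition 6.** *Let $(G,X)$ be a stage. Let $N$ be generated by the elements $h^k$, where $h$ has infinite order and $\tau(h)\le t$. Then there is a stage $(\bar G,\bar X)$ with $\bar G=G/N$, and an equivariant map $x\mapsto\bar x$ from $X$ to $\bar X$ satisfying $d(\bar x,\bar y)\le d(x,y)/t+1$.*

### 5.1 Coning off and rescaling

Define a graph $\dot X$ with two kinds of vertices. Each vertex $a$ comes with a convex set $C_a\subset X$.

* For each $x\in X$ there is a *ball vertex* $\iota x$, with $C_{\iota x}=\{x\}^{+t}$.
* For each maximal infinite cyclic subgroup $\langle h\rangle$ with $\tau(h)\le t$ there is a *cone vertex* $v$. We put $E_v=\langle h\rangle$ and $C_v=A(h)$.

Join distinct vertices $a,b$ if $C_a\bowtie C_b$. The group $G$ acts on $\dot X$. The stabilizer of a cone vertex $v$ is $E_v$, and $E_v\cap E_w=1$ for $v\ne w$.

Put $U_a=C_a^{+1}$. This set is convex, and $U_a\cap U_b\ne\emptyset$ when $a,b$ are adjacent. From the definitions, $\iota$ sends edges to edges, $d(\iota x,\iota y)\le d(x,y)/t+1$, and
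$$x\in C_a^{+t}\ \Longrightarrow\ d(\iota x,a)\le1.\tag{2}$$
By (H2) and properness, each $x$ lies in only finitely many $U_a$. So $\dot X$ has finitely many orbits of vertices and edges.

*The graph $\dot X$ is good.* It is connected by (2), and has no short hole by (C). Given a loop $(a_i)$, choose $x_i\in U_{a_{i-1}}\cap U_{a_i}$. By (2), the path $\iota[x_i,x_{i+1}]$ lies in the closed star of $a_i$. So the loop is homotopic in the flag complex to the image of a loop of $X$, and is null-homotopic.

For $a\ne b$ we have
$$\operatorname{diam}(C_a^{+t}\cap C_b^{+t})\le80t.\tag{3}$$
This is clear if one of them is a ball vertex. For two cone vertices, the generators move each vertex of the intersection by at most $4t$, and Lemma 5(c) applies.

Let $v$ be a cone vertex and let $b,b'\in\operatorname{Lk}(v)$. For $x\in U_v\cap U_b$ and $x'\in U_v\cap U_{b'}$, we claim that
$$d(x,x')\le160t\max\{1,\angle_v(b,b')\}.\tag{4}$$
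It suffices to treat equal or adjacent $b,b'$. Choose $x''\in U_b\cap U_{b'}$. The three sides of a triangle $xx'x''$ lie in $U_v$, $U_{b'}$ and $U_b$. Some vertex is within $\delta+1$ of all three sides. By (3) it is within $80t$ of both $x$ and $x'$, which proves (4).

Put $N_v=E_v^k$ for cone vertices and $N_v=1$ for ball vertices. These groups generate $N$. A nontrivial element of $N_v$ moves every vertex of $X$ by at least $k/M$. By (4), Lemma 4 applies to $\dot X$ with
$$\Theta=\frac{k}{160Mt},$$
which is as large as we wish. The vertex $v$ supplied by that lemma is always a cone vertex. Together with Lemma 3(b), this gives:

**(5)** *If $g\in N$, and $o$ is joined to $go$ by a path of length $O(1)$ with no interior cone vertex, then $g\in N_o$.*

In particular, no nontrivial element of $N$ moves a vertex of $X$ by $O(1)$. Hence:

**(6)** *For $x\in X$, an element of $\bar G$ has at most one lift to $G$ that moves $x$ by $O(1)$. Such lifts at $x$ and at $y$ agree if $d(x,y)=O(1)$. If all elements of a subgroup have such lifts at $x$, the lifts form an isomorphic subgroup of $G$.*

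We use (5) and (6) with only finitely many bounds, so one lower bound on $k$ suffices.

### 5.2 The quotient graph

Let $\bar X=\dot X/N$. Write $\bar a$ for the image of $a\in\dot X$, and $\bar x$ for the image of $\iota x$. By (5), adjacent vertices have distinct images. The stabilizer of $\bar a$ is the image of the stabilizer of $a$, so it is cyclic of order dividing $k$. Thus $\bar G$ acts geometrically on $\bar X$.

*Every closed path of length at most $\ell$ in $\bar X$ has a closed lift, with any prescribed lift of its first edge.* To see this, lift it to a path from $o$ to $go$, with $g\in N$. If $g\notin N_o$, take $v,\rho$ from Lemma 4. By Lemma 3(b), $v$ is an interior vertex of the path. Applying $\rho$ to the part after $v$ gives another lift, with the same first edge, ending at $\rho go$. Induction on rank finishes the argument.

A short hole in $\bar X$ would therefore lift to a short hole in $\dot X$. The flag complex of $\bar X$ is simply connected, because that of $\dot X$ is and $N$ is generated by elements fixing vertices. So $\bar X$ is good.

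Since triangles lift, paths in links lift. Consequently a path whose turns at cone vertices are at most $\theta$, where $\theta\ge1$, has a lift $a_0,\dots,a_j$ with the same property. For any $x_i\in U_{a_{i-1}}\cap U_{a_i}$ we then have
$$d(x_i,x_{i+1})\le160t\theta.\tag{7}$$
At cone vertices this is (4). At ball vertices it holds because $\operatorname{diam}U_{\iota x}\le4t$. Applying this to a geodesic gives:

**(8)** *Let $x\in X$ and $\bar g\in\bar G$. Suppose $d(\bar x,\bar g\bar x)\le j$, and $\angle_z(\bar x,\bar g\bar x)\le\theta$ for every cone vertex $z$ of $\bar X$. Then $\bar g$ has a lift that moves $x$ by at most $160t\theta(j+1)$.*

### 5.3 Conditions (F) and (A)

**Condition (F).** A finite subgroup $H\le\bar G$ preserves a clique. If the clique is one vertex, we are done.

Otherwise, lift one of its edges to an edge $ab$ and choose $x\in U_a\cap U_b$. Then $\bar x$ is equal or adjacent to each of two vertices of the clique. So for each $h\in H$ and each cone vertex $z$, there is a path of length at most $3$ from $\bar x$ to $h\bar x$ that avoids $z$. By Lemma 3(b), (8) and (6), $H$ is isomorphic to a subgroup of $G$. This proves (F).

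**Condition (A).** Let $\gamma=[\xi,\eta]$ be a geodesic of $\bar X$ of length at least $R$, and put $\mathcal S=\mathcal S(\xi,\eta)$. Delete a segment of length $3r$ from each end to obtain $\gamma'$, of length at least $2J$. By (H1), elements of $\mathcal S$ move the vertices of $\gamma'$ by at most $2r$.

Call a cone vertex of $\gamma'$ *sharp* if the turn of $\gamma$ there exceeds $3\beta$. At least one of the following two cases occurs.

*Case 1: there are distinct sharp vertices $\bar v,\bar w$ at distance at most $J$, with no sharp vertex between them.*

We first show that an element $\bar g\in\bar G$ fixing both is trivial. Lift the segment between them to $v=a_0,\dots,a_j=w$ as in (7). Put $x=x_1$ and $y=x_j$, so that $d(x,y)=O(1)$.

Every cone vertex $z$ is avoided by a path of length at most $2J+2$ from $\bar x$ to $\bar g\bar x$. If $z\ne\bar v$, go through $\bar v$. If $z=\bar v$, follow $\bar a_1,\dots,\bar w$ and return along the translate of this segment by $\bar g$. The same holds for $\bar y$.

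By (8) and (6), one lift $g$ of $\bar g$ moves both $x$ and $y$ by $O(1)$. Now $gv\in Nv$, and the path $v,\ \iota[x,gx],\ gv$ has no interior cone vertex. So $gv=v$ by (5). Likewise $gw=w$. Hence $g\in E_v\cap E_w=1$.

Now let $\bar g\in\mathcal S$. The geodesics $[\xi,\bar g^{-1}\xi]$ and $[\eta,\bar g^{-1}\eta]$ avoid $\bar v$, so
$$\angle_{\bar g\bar v}(\xi,\eta)=\angle_{\bar v}(\bar g^{-1}\xi,\bar g^{-1}\eta)>3\beta-2\beta=\beta.$$
Thus $\bar g\bar v$ lies on $\gamma$. Its distance from $\xi$ differs from that of $\bar v$ by at most $r$. The same applies to $\bar w$, and therefore $|\mathcal S|\le(2r+1)^2\le M$.

A subgroup $H\subset\mathcal S$ has odd order by (F). It permutes the extreme points of the orbit $H\bar v\subset\gamma$, so it fixes them. Hence $H$ fixes $\bar v$, and similarly $\bar w$. So $H=1$.

*Case 2: $\gamma'$ contains a segment $\bar a_0,\dots,\bar a_J$ with no sharp interior vertex.*

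Lift it as in (7), and put $x=x_1$ and $y=x_J$. Then
$$d(x,y)=O(1),\qquad d(\bar x,\bar y)\ge J-2,\qquad d(x,y)\ge(J-3)t.$$

For every cone vertex $z$ we have $\angle_z(\bar x,\bar y)\le6\beta$. Indeed, if $z$ is not interior to the segment, the path $\bar x,\bar a_1,\dots,\bar a_{J-1},\bar y$ gives the bound $\beta+6$. If $z=\bar a_i$ is interior, use the paths $\bar x,\bar a_0,\dots,\bar a_{i-1}$ and $\bar a_{i+1},\dots,\bar a_J,\bar y$, together with the turn at $z$. They give the bound $5\beta+6$.

Let $\bar g\in\mathcal S$. The geodesics $[\bar x,\bar g\bar x]$ and $[\bar y,\bar g\bar y]$ have length at most $2r+2$, so they are disjoint. At each cone vertex $z$, one of the angles $\angle_z(\bar x,\bar g\bar x)$ and $\angle_z(\bar y,\bar g\bar y)$ is therefore at most $\beta$. By the triangle inequality, both are at most $13\beta$.

By (8) and (6), $\bar g$ has a unique lift that moves both $x$ and $y$ by at most $u=c_0t$. Since $t\ge R$, we have $d(x,y)\ge K(R+u)$. Assume $\mathcal S\ne\{1\}$. By Lemma 5(b), all these lifts lie in one maximal infinite cyclic subgroup $\langle h\rangle$, and $x,y\in A(h)^{+Kc_0t}$.

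If $\tau(h)\le t$, then $\langle h\rangle$ defines a cone vertex within $Kc_0+2$ of both $\iota x$ and $\iota y$. This contradicts $d(\bar x,\bar y)\ge J-2$. So $\tau(h)>t$, and each lift is $h^i$ with $|i|\le c_0$. Hence $|\mathcal S|\le2c_0+1\le M$. By (6), a subgroup contained in $\mathcal S$ lifts to a finite subgroup of $\langle h\rangle$, so it is trivial. This proves (A).

### 5.4 Condition (C)

Let $\bar C\subset\bar X$ be nonempty and convex. A *lift* of $\bar C$ is a component $C$ of its preimage in $\dot X$. The group $N$ permutes the lifts transitively, each lift maps onto $\bar C$, and $N_vC=C$ for every $v\in C$.

*Lifts are convex.* We check (S2). Let $a,b\in C$ be distinct and non-adjacent, with common neighbours $c\in C$ and $z\ne c$. It suffices to show that $\bar a,\bar b$ are distinct and non-adjacent, since then $\bar z\in\bar C$ and so $z\in C$.

Otherwise, choose $g\in N$ with $d(b,ga)\le1$, of least rank for the base vertex $o=a$. Then $ga\ne a$. The vertex $v$ from Lemma 4 lies on both paths $a,c,b,ga$ and $a,z,b,ga$, and is not an endpoint. So $v=b$. Then $d(b,\rho ga)\le1$, contradicting minimality.

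*The set $A=\bigcup_{a\in C}U_a$ is $q$-quasiconvex in $X$, where $q$ depends only on $\delta$.* Suppose $x\in U_a$ and $y\in U_b$, with $a,b\in C$ and $d(x,y)=j$. Then $d(a,b)\le j+2$ by (2). Since $C$ is convex, $x$ and $y$ are joined in $A$ by at most $j+3$ geodesic segments. By repeated bisection, $[x,y]$ lies within $\delta\lceil\log_2(j+3)\rceil$ of $A$.

Let $z\in[x,y]$ maximize $e=d(z,A)$. On each side of $z$, take the vertex of $[x,y]$ at distance $2e$ from $z$, or the endpoint if that comes first. Join these two vertices to nearest vertices $x',y'\in A$. The two connecting segments stay at distance at least $e$ from $z$, and $d(x',y')\le6e$. Quadrilaterals are $2\delta$-slim, so
$$e\le2\delta+\delta\lceil\log_2(6e+3)\rceil.$$
This bounds $e$ in terms of $\delta$, as claimed.

Let $Z(C)$ be the convex hull of $A$. We require $t\ge q+3\delta+2$. Then Lemma 2 and (2) give
$$\iota\bigl(Z(C)^{+1}\bigr)\subset C^{+1}.\tag{9}$$
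By Lemma 3(b), for every cone vertex $v\notin C$,
$$\angle_v(\iota x,\iota y)\le9\qquad\text{for all }x,y\in Z(C)^{+1}.\tag{10}$$

Define
$$\bar C\bowtie\bar C'\iff Z(C)\bowtie Z(C')\text{ for some lifts }C,C'.$$
This relation is symmetric and $\bar G$-invariant. Intersecting sets have intersecting lifts, so they are related. Related sets are at distance at most $2$, by (9).

Suppose $\bar C_1,\dots,\bar C_j$ is a short hole for this relation. Choose successive lifts $C_1,\dots,C_j,C_{j+1}=gC_1$, with $g\in N$, such that $Z(C_i)\bowtie Z(C_{i+1})$ for $1\le i\le j$. Keep $C_1$ fixed, choose $x_0\in Z(C_1)$, and put $o=\iota x_0$. Among all such chains, take one for which $g$ has least rank.

Suppose $g\ne1$, and take $v,\rho$ from Lemma 4. Choose $x_i\in Z(C_i)^{+1}\cap Z(C_{i+1})^{+1}$ for $1\le i\le j$, and put $x_{j+1}=gx_0$. If $v$ belonged to none of the $C_i$, then (10) would give
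$$\Theta-3\le\angle_v(o,go)\le9(\ell+1),$$
which is false for large $k$. So $v\in C_i$ for some $i$, and $\rho C_i=C_i$. Apply $\rho$ to $C_i,\dots,C_{j+1}$. The result is a chain of the same kind from $C_1$ to $\rho gC_1$, contradicting minimality.

Thus $g=1$, and $Z(C_1),\dots,Z(C_j)$ is a cycle for the relation on $X$. Non-consecutive members are unrelated, because the corresponding $\bar C_i$ are unrelated. This contradicts (C) for $X$. So (C) holds for $\bar X$, and Proposition 6 is proved. ∎

## 6. Proof of Theorem C

The free group $G_0=F$ acting on its Cayley tree $X_0$ is a stage. Condition (F) is clear. For (A), an element of $\mathcal S(x,y)$ moves a middle vertex of $[x,y]$ along $[x,y]$ by at most $r$. The action is free, so $|\mathcal S(x,y)|\le2r+1$, and $F$ has no nontrivial finite subgroup. For (C), let $\bowtie$ be intersection: the intersection graph of subtrees of a tree has no holes.

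Proposition 6 now gives stages $(G_s,X_s)$ for all $s$, with the same constants. Each $G_s$ is hyperbolic, and is a quotient of $F$ by $k$th powers. It therefore maps onto $(\mathbb Z/k)^m$ and is not cyclic. By (F), it is infinite.

Suppose $g\in F$ had infinite order in every $G_s$. Each step divides its stable translation length by at least $t$. At some stage this length is at most $t$, and then $g^k=1$ at the next stage, a contradiction. So $g$ has finite order in some $G_s$, and this order divides $k$ by (F). The direct limit is therefore $B(m,k)$.

Finally, let $P$ be a finite subset of $G_s$. Enlarge it so that it generates $G_s$. Choose a ball $C\subset X_s$ with $gC\cap C\ne\emptyset$ for all $g\in P$, and put
$$S=\{g\in G_s:gC\bowtie C\}.$$
This set is symmetric and contains $P$. It is finite, because $d(gC,C)\le2$ for $g\in S$. Its Cayley graph is the graph of $\bowtie$ on the indexed family $(gC)_{g\in G_s}$, which has no short hole by (C). So $G_s$ is square-free. ∎
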